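# Elementary amenable Sasaki and Kähler groups are virtually nilpotent

Claude

*Autonomous unpublished manuscript*

**Abstract.** X. Chen proved that a solvable fundamental group of a compact Sasakian manifold is virtually nilpotent, extending a theorem of Delzant on Kähler groups. We replace "solvable" by "elementary amenable" in both theorems. We also determine which elementary amenable quotients of these groups are virtually nilpotent, and which have finitely generated kernel. The main tool holds for every finitely generated group $G$: if $G/N$ is nilpotent, then $N$ is finitely generated if and only if $N[G,G]$ is.

## 1. Introduction

A *Sasaki group* is the fundamental group of a closed connected Sasakian manifold of dimension at least 3. A *Kähler group* is the fundamental group of a closed connected Kähler manifold. Both classes are closed under passing to finite-index subgroups. We write $G'=[G,G]$, $\gamma_1G=G$ and $\gamma_{i+1}G=[\gamma_iG,G]$.

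### Previous results

Chen's main theorem [Ch, Theorem 1.4] says that a Sasaki group has at most one end, and is virtually nilpotent if it is solvable.

The Kähler case of the second statement is due to Delzant [D2], after work of Arapura–Nori [AN] and Campana [Ca1]. Delzant also showed that a solvable quotient which is not virtually nilpotent forces a finite cover to fibre over a hyperbolic orbifold curve. Campana [Ca2] extended this to Kähler orbifolds, and Chen's proof uses that extension. Solvable quotients with finitely generated kernel are treated in [BMS], and Kasuya [Ka] gave another proof for polycyclic Sasaki groups. Extensions to quasi-projective varieties appear in preprints of Rogov [Rog] and Liu [L2].

All of these nilpotency theorems assume virtual solvability. For amenable Kähler groups, Delzant's work shows that the commutator subgroup is finitely generated; see also [L1].

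Jiang and Li [JL] have recently announced that every Kähler group is projective, and hence Sasaki by [Ch, Proposition 1.2]. We do not use this.

### New results

The *elementary amenable* groups form the smallest class that contains all finite and abelian groups and is closed under subgroups, quotients, extensions and directed unions. Even finitely presented elementary amenable groups need not be virtually solvable, as Houghton's groups show.

**Theorem A.** *Every elementary amenable Sasaki or Kähler group is virtually nilpotent. More generally, for any Sasaki or Kähler group $\Gamma$, exactly one of the following holds.*

1. *A finite-index subgroup of $\Gamma$ maps onto the fundamental group of a closed orientable surface of genus at least 2.*
2. *Whenever $N\trianglelefteq\Gamma$ and $\Gamma/N$ is elementary amenable, $\Gamma/N$ is virtually nilpotent and $N$ is finitely generated.*

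In case (2), for example, every term of the derived series of $\Gamma$ is finitely generated.

Theorem A follows from a result that describes each quotient individually, in case (1) as well. A *fibration* of a group $G$ is an epimorphism $q:G\to\Lambda$ with finitely generated kernel, where $\Lambda$ is a cocompact lattice in $\mathrm{PSL}_2(\mathbb R)$.

A *shadow* of a normal subgroup $N\trianglelefteq\Gamma$ is a group $\Lambda/q(N)$, where $q:\Gamma_0\to\Lambda$ is a fibration of a finite-index subgroup $\Gamma_0\le\Gamma$ containing $N$. Thus the shadow is the largest quotient of $\Gamma_0/N$ that factors through $q$.

In Section 3 we define a class of groups $\mathcal W$ that is closed under subgroups, extensions and directed unions. It contains all elementary amenable groups, all free groups, and the group $\mathrm{PL}_+([0,1])$ of increasing piecewise linear homeomorphisms of the interval.

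**Theorem B.** *Let $\Gamma$ be a Sasaki or Kähler group and $N\trianglelefteq\Gamma$. Suppose that $E=\Gamma/N$ is elementary amenable or, more generally, belongs to $\mathcal W$.*

* *(a) $E$ is virtually nilpotent if and only if every shadow of $N$ is virtually nilpotent.*
* *(b) If every shadow of $N$ is finite, in particular if there are none, then $E$ is virtually nilpotent and $N$ is finitely generated.*
* *(c) If $N$ is finitely generated and $E$ has no nonabelian free subgroup, then every shadow of $N$ is finite.*

So for elementary amenable $E$, the kernel $N$ is finitely generated exactly when all its shadows are finite, and $E$ is then virtually nilpotent.

To my knowledge, Theorems A and B are new even for smooth projective varieties. I do not prove them for arbitrary amenable groups.

The geometric facts we use are known. The new ingredient is group-theoretic. Delzant reduces from solvable to metabelian quotients by a structure theorem of Groves. That reduction fails for elementary amenable groups: every proper quotient of $A_5\wr\mathbb Z$ is cyclic. We use the following theorem instead.

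**Theorem C.** *Let $G$ be a finitely generated group and $N\trianglelefteq G$, with $G/N$ nilpotent. Then $N$ is finitely generated if and only if $NG'$ is finitely generated. In particular, if $G'$ is finitely generated, then so is $\gamma_kG$ for every $k$.*

Klinge [Kl] gave a different criterion for such kernels, in terms of partial orders on $G/N$. Theorem C shows that real characters of $G$ suffice. The strategy of applying the Bieri–Neumann–Strebel theorem step by step along the lower central series is used for Torelli groups in [CEP].

Section 6 contains further consequences. One is a theorem on splittings that contains both parts of Chen's theorem. Another removes the dependence on the depth from the known finite generation results for the Johnson filtrations.

## 2. Proof of Theorem C

Let $K$ be a group with finite symmetric generating set $A$. Its Cayley graph has edges joining $k$ to $ka$ for $a\in A$.

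A nonzero homomorphism $\chi:K\to\mathbb R$ belongs to the Bieri–Neumann–Strebel invariant $\Sigma(K)$ if the full subgraph on $\{\chi\ge0\}$ is connected. This condition does not depend on $A$. A nonzero homomorphism outside $\Sigma(K)$ is called *exceptional*.

We use three standard facts; see [BNS], [St, Chapter A] and [Py, Chapter 11].

* **(S1)** A subgroup $L$ with $K'\le L\le K$ is finitely generated if and only if no exceptional character of $K$ vanishes on $L$.
* **(S2)** Let $p:K\to\bar K$ be onto and let $\chi:\bar K\to\mathbb R$ be nonzero. If $\chi$ is exceptional, so is $\chi\circ p$. The converse holds if $\ker p$ is finitely generated.
* **(S3)** Exceptional characters vanish on the centre.

The usual proof of (S3) pushes paths upward using a central element. The next lemma uses a distorted element in the same way.

**Lemma 2.1.** *Let $G$ have a finite symmetric generating set $S$, and let $K\trianglelefteq G$ be finitely generated. Let $\chi:K\to\mathbb R$ be a homomorphism invariant under conjugation by $G$. If $|\chi(t)|/|t|_S$ is unbounded on $K\setminus\{1\}$, then $\chi\in\Sigma(K)$.*

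*Proof.* Fix a finite symmetric generating set $A$ of $K$. For a path $p$ in its Cayley graph, let $v(p)$ be the minimum of $\chi$ on the vertices of $p$.

For $s\in S$ and $a\in A$, choose a word $w_{s,a}$ in $A$ representing $s^{-1}as$. Choose $C\ge0$ such that $\chi(u)\ge-C$ for every prefix $u$ of each of these finitely many words.

Let $p$ be a path from $x$ to $y$, and let $s\in S$. Replace each edge $(k,ka)$ of $p$ by the path that starts at $s^{-1}ks$ and is labelled $w_{s,a}$. Since $\chi(s^{-1}ks)=\chi(k)$, we obtain a path $p^s$ from $s^{-1}xs$ to $s^{-1}ys$ with
$$v(p^s)\ge v(p)-C. \tag{1}$$

By hypothesis there is an element $t=s_1\cdots s_m\in K$, with $s_j\in S$, such that $\chi(t)\ge Cm+1$. Apply (1) successively with $s_1,\dots,s_m$. This gives a path from $t^{-1}xt$ to $t^{-1}yt$ on which $\chi\ge v(p)-Cm$. Translate that path on the left by $t\in K$. The result is a path $p_1$ from $xt$ to $yt$ with
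$$v(p_1)\ge v(p)-Cm+\chi(t)\ge v(p)+1.$$
Iterating, we get paths $p_n$ from $xt^n$ to $yt^n$ with $v(p_n)\ge v(p)+n$.

Now suppose $\chi(x),\chi(y)\ge0$, and choose $n$ with $v(p_n)\ge0$. In the Cayley graph for $A\cup\{t^{\pm1}\}$, follow $x,xt,\dots,xt^n$, then $p_n$, then $yt^n,\dots,yt,y$. This path joins $x$ to $y$ inside $\{\chi\ge0\}$. Hence $\chi\in\Sigma(K)$. ∎

*Proof of Theorem C.* Subgroups of finitely generated nilpotent groups are finitely generated. So if $N$ is finitely generated, then $NG'$ is too.

Conversely, suppose $NG'$ is finitely generated, and put $K_i=N\gamma_iG$. Then $K_2=NG'$, and $K_i=N$ for large $i$. It suffices to show that if $i\ge2$ and $K_i$ is finitely generated, then so is $K_{i+1}$.

We have $[K_i,G]\le K_{i+1}$. Let $\chi:K_i\to\mathbb R$ be a nonzero homomorphism vanishing on $K_{i+1}$. Then $\chi$ is $G$-invariant. It vanishes on $N$, so it is nonzero on $\gamma_iG$. Hence $\chi([x,y])\ne0$ for some $x\in\gamma_{i-1}G$ and $y\in G$.

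The element $[x,y]$ is central modulo $\gamma_{i+1}G$. Therefore $t_n=[x^n,y^n]\in K_i$ is congruent to $[x,y]^{n^2}$ modulo $\gamma_{i+1}G$, and
$$\chi(t_n)=n^2\chi([x,y]),\qquad |t_n|_S\le2n(|x|_S+|y|_S).$$
Lemma 2.1 gives $\chi\in\Sigma(K_i)$. By (S1), $K_{i+1}$ is finitely generated. ∎

"Nilpotent" cannot be replaced by "polycyclic" in Theorem C. For the figure-eight knot group $G$, the subgroup $G'$ is free of rank two. So $G/G''$ is polycyclic, but $G''$ is not finitely generated.

## 3. A criterion for virtual nilpotence

Recall that virtually polycyclic groups are finitely generated, and that they form a class closed under subgroups, quotients and extensions.

Call a finitely generated group $G$ *tame* if every $M\trianglelefteq G$ with $G/M$ virtually polycyclic is finitely generated. Let $\mathcal W$ be the class of groups in which every finitely generated tame subgroup is virtually polycyclic.

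**Lemma 3.1.** *Let $G$ be tame. Then every quotient of $G$ is tame. So is every $M\trianglelefteq G$ with $G/M$ virtually polycyclic.*

*Proof.* The first assertion follows by taking preimages.

For the second, $M$ is finitely generated because $G$ is tame. Let $L\trianglelefteq M$ with $M/L$ virtually polycyclic. There are a finite-index subgroup $H\le M$ and an integer $d$ such that the derived subgroup $H^{(d)}$ lies in $L$. Since $M$ is finitely generated, we may take $H$ characteristic in $M$. Then every $H^{(j)}$ is normal in $G$, and $G/H$ is virtually polycyclic.

If $G/H^{(j)}$ is virtually polycyclic, then $H^{(j)}$ is finitely generated by tameness, so $G/H^{(j+1)}$ is virtually polycyclic. By induction, $G/H^{(d)}$ is virtually polycyclic and $H^{(d)}$ is finitely generated. The subgroup $L/H^{(d)}$ of $G/H^{(d)}$ is also finitely generated. Hence so is $L$. ∎

**Lemma 3.2.** *The class $\mathcal W$ is closed under subgroups, directed unions and extensions. It contains all elementary amenable groups, all free groups, and $\mathrm{PL}_+([0,1])$.*

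*Proof.* Closure under subgroups and directed unions is immediate, since the definition concerns only finitely generated subgroups.

Suppose that $A\trianglelefteq E$, that $A$ and $E/A$ lie in $\mathcal W$, and that $G\le E$ is tame. The group $G/(G\cap A)$ is a tame subgroup of $E/A$, so it is virtually polycyclic. By Lemma 3.1, $G\cap A$ is then tame, and so it is virtually polycyclic. Thus $G$ is virtually polycyclic, and $E\in\mathcal W$.

Finite and abelian groups belong to $\mathcal W$. By Chou [Cho, §2], every elementary amenable group is obtained from these by extensions and directed unions alone. So it belongs to $\mathcal W$.

A tame group has finitely generated commutator subgroup. In particular, a tame free group is cyclic, so free groups belong to $\mathcal W$.

Finally, let $G\le\mathrm{PL}_+([0,1])$ be tame, and let $J$ be a component of the complement of its common fixed set. Every element of $G'$ is the identity near both ends of $J$. Since $G'$ is finitely generated, its support in $J$ is relatively compact in $J$. This support is $G$-invariant, so if it were nonempty, its infimum would be a fixed point of $G$ in $J$. Thus $G'=1$, and $G$ is finitely generated abelian. ∎

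**Proposition 3.3.** *Let $E\in\mathcal W$ be finitely generated. Suppose that*

* *(H1) every finite-index subgroup of $E$ has finitely generated commutator subgroup, and*
* *(H2) every virtually polycyclic quotient of $E$ is virtually nilpotent.*

*Then $E$ is virtually nilpotent.*

*Proof.* Let $M\trianglelefteq E$ with $E/M$ virtually polycyclic. By (H2), there is a finite-index subgroup $E_0\ge M$ with $E_0/M$ nilpotent. By (H1), $E_0'$ is finitely generated, and hence so is $ME_0'$. Theorem C shows that $M$ is finitely generated.

So $E$ is tame. Since $E\in\mathcal W$, it is virtually polycyclic. By (H2), it is virtually nilpotent. ∎

We next recall how a failure of (H2) is detected. For a character $\theta:G\to\mathbb C^*$, let $\mathbb C_\theta$ be the corresponding $G$-module. A homomorphism $\rho:G\to\mathrm{Aff}(\mathbb C)$ has the form
$$\rho(g)z=\theta(g)z+c(g),$$
where $c$ is a 1-cocycle with values in $\mathbb C_\theta$. Call $\rho$ *essential* if $\theta$ has infinite image and $\rho(G)$ contains a nontrivial translation.

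An essential representation has the following three properties.

* The group $\rho(G)$ has no fixed point, so $[c]\ne0$ in $H^1(G,\mathbb C_\theta)$.
* The centre of $\rho(G)$ is trivial. A central element commutes with a nontrivial translation, so it is a translation. It also commutes with an element of multiplier different from 1, so it is trivial.
* The group $\rho(G)$ is not virtually nilpotent. Each finite-index subgroup contains a translation by some $b\ne0$ and an element of multiplier $\lambda\ne1$. Their iterated commutators include the translations by $(\lambda-1)^nb\ne0$.

**Lemma 3.4.** *A virtually polycyclic group $P$ that is not virtually nilpotent has a finite-index subgroup with an essential representation.*

*Proof.* By Mal'cev's theorem [Rob, 15.1.6], there is a finite-index subgroup $P_0$ such that $A=P_0'$ is nilpotent. The abelian group $P_0/A$ acts on the finite-dimensional space $V=(A/A')\otimes\mathbb C$, which is a direct sum of generalized weight spaces.

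Suppose all the weights have finite order. Then some finite-index subgroup $P_1$, with $A\le P_1\le P_0$, acts unipotently on $V$ and trivially on the finite torsion subgroup of $A/A'$. So $P_1/A'$ is nilpotent. By Hall's criterion [Rob, 5.2.10], nilpotence of $A$ and of $P_1/A'$ implies nilpotence of $P_1$. This is a contradiction.

Hence some weight $\theta$ has infinite order, and there is a nonzero $P_0$-equivariant homomorphism $A\to\mathbb C_\theta$. Since $P_0/A$ is abelian and $\theta\ne1$, we have $H^2(P_0/A,\mathbb C_\theta)=0$. By the five-term exact sequence, the homomorphism extends to a cocycle on $P_0$. The associated affine representation is essential. ∎

## 4. The geometric input

Let $X$ be a compact Kähler manifold, and let $X\to C$ be a surjective holomorphic map with connected fibres onto a hyperbolic orbifold curve. Give each point of $C$ the multiplicity equal to the gcd of the multiplicities of the components of its fibre. The resulting orbifold is still hyperbolic, and its group maps onto the original orbifold group. The epimorphism from $\pi_1(X)$ to the new orbifold group has as kernel the image of the fundamental group of a smooth fibre [Py, Chapter 2]. So it is a fibration in our sense.

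With this convention, the following are published theorems about a Kähler group $\Pi$.

* **(K1)** (Delzant [D2, Théorème 1.1].) Every exceptional character $\Pi\to\mathbb R$ factors through a fibration of $\Pi$.
* **(K2)** (Beauville, Simpson, Campana [Be, Si, Ca1]; see also [D1].) If $\theta:\Pi\to\mathbb C^*$ has infinite order and $H^1(\Pi,\mathbb C_\theta)\ne0$, then $\theta$ factors through a fibration of $\Pi$.
* **(K3)** (Simpson [Si] in the projective case, Wang [W] in general.) For each $k$, the set
$$V_k(\Pi)=\{\theta:\dim H^1(\Pi,\mathbb C_\theta)\ge k\}$$
is a finite union of translates of subtori of $\mathrm{Hom}(\Pi,\mathbb C^*)$ by characters of finite order.

The next lemma is a case of the known fact that fundamental groups of projective orbifolds are projective; see [JL, §2] and the references there. We include a proof.

**Lemma 4.1.** *A Sasaki group $\Gamma$ has a central cyclic subgroup $Z$ such that $\Gamma/Z$ is a Kähler group.*

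*Proof.* Write $\Gamma=\pi_1(M)$, with $\dim M=2n+1$. We may take the Sasakian structure to be quasi-regular. Then $M$ is the unit circle bundle of a negative holomorphic line orbibundle $L$ on the compact complex orbifold $M/S^1$ [BG, §7.1]. Let $Z\le\Gamma$ be the central cyclic subgroup generated by an orbit loop.

The orbifold $\mathbb P(L^{\oplus3}\oplus\mathcal O^{\oplus3})$ has underlying space
$$W=(M\times\mathbb P^5)/S^1,\qquad u\cdot(m,[x:y])=(um,[u^{-1}x:y]),$$
where $x,y\in\mathbb C^3$. For large $r$, the line orbibundle $\mathcal O(1)\otimes L^{-r}$ is positive. By Baily's embedding theorem [Ba], $W$ is a projective variety. It has dimension $n+5$.

Let $D\subset W$ be the subvariety where $x=0$ or $y=0$. It has dimension $n+2$. The set $U=\{x\ne0,\ y\ne0\}\subset\mathbb P^5$ is simply connected, and $S^1$ acts freely on it. Thus $W\setminus D=(M\times U)/S^1$ is smooth, and its fundamental group is $\Gamma/Z$.

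The intersection $Y$ of $W$ with $n+3$ general hyperplanes misses $D$ and is a smooth projective surface. A general hyperplane section of a smooth connected quasi-projective variety of dimension at least three is connected and has the same fundamental group [GM, Part II, §5.1]. Applying this repeatedly to $W\setminus D$ gives $\pi_1(Y)\cong\Gamma/Z$. ∎

**Proposition 4.2.** *Let $\Gamma$ be a Sasaki or Kähler group.*

* *(a) Every exceptional character of $\Gamma$ factors through a fibration.*
* *(b) Every essential representation $\rho:\Gamma\to\mathrm{Aff}(\mathbb C)$ factors through a fibration.*

*Proof.* We first reduce to the Kähler case. Let $\Gamma$ be Sasaki, and take $Z$ from Lemma 4.1. An exceptional character kills $Z$ by (S3), and descends to an exceptional character of $\Gamma/Z$ by (S2). An essential representation kills $Z$ because its image has trivial centre. Since $Z$ is finitely generated, a fibration of $\Gamma/Z$ gives a fibration of $\Gamma$.

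So assume $\Gamma$ is Kähler. Then (a) is (K1).

For (b), write $\rho(g)z=\theta(g)z+c(g)$. By (K2), $\theta$ factors through a fibration $q:\Gamma\to\Lambda$. Let $K=\ker q$. The restriction $c|_K$ belongs to the space $\mathrm{Hom}_\Gamma(K,\mathbb C_\theta)$ of equivariant homomorphisms. It suffices to prove that this space is zero.

Regard $B=\mathrm{Hom}(\Lambda,\mathbb C^*)$ as an algebraic subgroup of $\mathrm{Hom}(\Gamma,\mathbb C^*)$. Use the standard presentation
$$\Lambda=\Big\langle a_1,b_1,\dots,a_g,b_g,x_1,\dots,x_r\ \Big|\ \prod_i[a_i,b_i]\prod_jx_j,\ \ x_1^{m_1},\dots,x_r^{m_r}\Big\rangle .$$
Let $\eta\in B\setminus\{1\}$. For a cocycle with values in $\mathbb C_\eta$, the relator $x_j^{m_j}$ forces the value at $x_j$ to vanish when $\eta(x_j)=1$, and imposes no condition otherwise. The long relator imposes one further linear condition, and the coboundaries form a line. Hence
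$$\dim H^1(\Lambda,\mathbb C_\eta)=2g-2+\#\{j:\eta(x_j)\ne1\}.$$
This function is locally constant on $B\setminus\{1\}$.

Poincaré duality over $\mathbb C$ gives $H^2(\Lambda,\mathbb C_\eta)\cong H_0(\Lambda,\mathbb C_\eta)=0$. The five-term sequence therefore yields
$$\dim H^1(\Gamma,\mathbb C_\eta)=\dim H^1(\Lambda,\mathbb C_\eta)+\dim\mathrm{Hom}_\Gamma(K,\mathbb C_\eta). \tag{2}$$
The last term is the dimension of a weight space in $\mathrm{Hom}(K,\mathbb C)$. Since $K$ is finitely generated, it is nonzero for only finitely many $\eta$.

Suppose it is nonzero at $\theta$, and put $k=\dim H^1(\Lambda,\mathbb C_\theta)+1$. By (2), $\theta$ is an isolated point of $V_k(\Gamma)\cap B$. By (K3), we have $\theta\in\tau T\subseteq V_k(\Gamma)$ for a subtorus $T$ and a character $\tau$ of finite order.

The coset $\tau T$ is open in the algebraic group $H=\langle\tau\rangle T$. So $\theta$ is an isolated point of the algebraic group $H\cap B$, which must therefore be finite. This contradicts the infinite order of $\theta$. ∎

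## 5. Proofs of Theorems B and A

*Proof of Theorem B.* (a) A shadow is a quotient of a finite-index subgroup of $E$. So if $E$ is virtually nilpotent, every shadow is too.

Suppose $E$ is not virtually nilpotent. By Proposition 3.3, (H1) or (H2) fails.

*Case 1: (H1) fails.* By (S1), some finite-index subgroup $E_0\le E$ has an exceptional character $\chi$. Let $\Gamma_0$ be the preimage of $E_0$, and let $p:\Gamma_0\to E_0$ be the projection. By (S2), $\chi\circ p$ is exceptional. By Proposition 4.2(a), it factors through a fibration $q:\Gamma_0\to\Lambda$.

Put $K=\ker q$. Then $p(K)$ is a finitely generated normal subgroup of $E_0$ on which $\chi$ vanishes. By the converse in (S2), $\chi$ descends to an exceptional character of
$$E_0/p(K)\cong\Gamma_0/NK\cong\Lambda/q(N).$$
By (S1), the commutator subgroup of this shadow is not finitely generated. So the shadow is not virtually nilpotent.

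*Case 2: (H2) fails.* By Lemma 3.4, there are a finite-index subgroup $\Gamma_0\le\Gamma$ containing $N$ and an essential representation $\rho$ of $\Gamma_0$ that kills $N$. By Proposition 4.2(b), $\rho$ factors through a fibration $q:\Gamma_0\to\Lambda$. The shadow $\Lambda/q(N)$ maps onto $\rho(\Gamma_0)$, so it is not virtually nilpotent.

(b) By (a), $E$ is virtually nilpotent. Choose a finite-index subgroup $\Gamma_0\ge N$ with $\Gamma_0/N$ nilpotent.

Suppose an exceptional character of $\Gamma_0$ vanishes on $N$. By Proposition 4.2(a), it induces a nonzero homomorphism from some shadow to $\mathbb R$. This is impossible, since every shadow is finite.

So $N\Gamma_0'$ is finitely generated by (S1). By Theorem C, $N$ is finitely generated.

(c) Let $\Lambda/q(N)$ be a shadow. A finitely generated normal subgroup of a lattice in $\mathrm{PSL}_2(\mathbb R)$ is trivial or has finite index. If $q(N)$ were trivial, a subgroup of $E$ would map onto $\Lambda$, and $E$ would contain a nonabelian free group. Hence $q(N)$ has finite index. ∎

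*Proof of Theorem A.* A cocompact lattice in $\mathrm{PSL}_2(\mathbb R)$ has a finite-index surface subgroup of genus at least 2. So if (1) fails, no finite-index subgroup of $\Gamma$ has a fibration. Lemma 3.2 and Theorem B(b) then give (2).

Suppose (1) holds. Passing to the normal core, we find a finite-index normal subgroup $\Gamma_0$ that maps onto a surface group $\pi$ of genus at least 2. Then $\Gamma/\Gamma_0'$ is virtually abelian. But $\Gamma_0'$ maps onto $\pi'$, which is not finitely generated. So (2) fails.

Finally, an elementary amenable group cannot satisfy (1). Taking $N=1$ in (2) shows that it is virtually nilpotent. ∎

The same proof shows that in case (2), the conclusion holds for all quotients in $\mathcal W$.

## 6. Further consequences

### Splittings

**Corollary 6.1.** *Suppose a Sasaki or Kähler group $\Gamma$ splits as a nontrivial amalgam, or as an HNN extension, over an elementary amenable subgroup $C$. Then either $\Gamma$ is virtually nilpotent, or $\Gamma$ has a fibration whose kernel is contained in $C$.*

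*Proof.* The action of $\Gamma$ on the Bass–Serre tree $T$ is minimal.

Suppose $T$ is a line or $\Gamma$ fixes an end. Then a subgroup of index at most two fixes an end, and so has a Busemann homomorphism to $\mathbb Z$. Its kernel is an increasing union of pointwise stabilizers of rays, each contained in a conjugate of $C$. Hence $\Gamma$ is elementary amenable, and Theorem A applies.

Otherwise, the centre of $\Gamma$ acts trivially on $T$, because the axis or fixed subtree of a central element is $\Gamma$-invariant. By Lemma 4.1, the action factors through a Kähler group $\Gamma/Z$, where $Z$ is cyclic. (Take $Z=1$ if $\Gamma$ is Kähler.)

By the Gromov–Schoen theorem [GS] (see also [D1, Py]), a minimal action of a Kähler group on a tree that is neither a point nor a line, with no fixed end, factors through a fibration. The resulting fibration of $\Gamma$ has a kernel that acts trivially on $T$, and hence lies in $C$. ∎

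Corollary 6.1 contains both parts of Chen's theorem.

* An infinite solvable Sasaki group has a finite-index subgroup that maps onto $\mathbb Z$. This subgroup splits over a solvable group and has no fibration, so it is virtually nilpotent.
* A Sasaki group with more than one end splits over a finite subgroup, by Stallings' theorem. A group having a fibration with finite kernel is one-ended. A virtually nilpotent group with more than one end is virtually $\mathbb Z$, which is excluded because Sasaki groups have even first Betti number.

### The lower central series

**Corollary 6.2.** *Let $\Gamma$ be a Sasaki or Kähler group, and let $k\ge2$. Then $\gamma_k\Gamma$ is finitely generated if and only if $\Gamma$ has no fibration $\Gamma\to\Lambda$ with $b_1(\Lambda)>0$.*

For Kähler groups, the case $k=2$ is Delzant's [D2].

*Proof.* By Theorem C, we may assume $k=2$. If $\Gamma'$ is not finitely generated, (S1) and Proposition 4.2(a) give such a fibration. Conversely, given such a fibration, $\Gamma'$ maps onto $\Lambda'$. This is a nontrivial normal subgroup of infinite index in $\Lambda$, so it is not finitely generated. ∎

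### The Johnson filtrations

**Corollary 6.3.** *Let $G$ be the Torelli group of a compact oriented surface of genus $g\ge4$ with at most one boundary component, or let $G=\mathrm{IA}_n\le\mathrm{Aut}(F_n)$ with $n\ge4$. Then every term of the lower central series and of the Johnson filtration of $G$ is finitely generated.*

The results of [CEP] for the $k$-th term require $g$ or $n$ to grow linearly with $k$.

*Proof.* In these ranges, $G$ and $G'$ are finitely generated [EH, CEP]. By Theorem C, so is every $\gamma_kG$. Since $G/\gamma_kG$ is finitely generated and nilpotent, every subgroup of $G$ containing $\gamma_kG$ is finitely generated. This includes the $k$-th term of the Johnson filtration. ∎
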